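\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pp}{\partial}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Flux}{\operatorname{Flux}}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{\textbf{Capacities, flux and the complex hyperbolicity\\ of tame almost complex structures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Biolley showed that, under curvature or Hessian bounds, slow polynomial growth of a Floer-theoretic capacity prevents all uniformly compatible almost complex structures from being hyperbolic. We remove these bounds and allow any subexponential growth, which is the optimal range. We prove a similar statement for the displacement energy. We then give a criterion with no growth, convexity or asphericity assumption: if a closed symplectic manifold has non-zero flux group, or a non-trivial symplectic circle action, then every tame almost complex structure has an entire curve. This applies to the product of $\T^2$ with any closed symplectic manifold. In the aspherical case the curves pass through every point. For the standard torus, we strengthen Bangert's theorem to the identical vanishing of the Kobayashi pseudo-distance.
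\end{abstract}

An almost complex structure $J$ is \textbf{tame} for a symplectic form $\omega$ if $\omega(\xi,J\xi)>0$ for $\xi\neq0$. An \textbf{entire curve} is a non-constant $J$-holomorphic map defined on $\C$, and a closed manifold without entire curves is \textbf{hyperbolic}. Hyperbolicity is an open condition on $J$, so entire curves have no local reason to persist. Bangert \cite{Ba} nevertheless proved that every tame structure on the standard torus has one. Which symplectic properties are responsible for this?

Biolley \cite{Bi} gave an answer in terms of a \textbf{capacity} $\mu(W)$, defined by Floer cohomology for compact domains $W$ with convex contact type boundary. Her main theorem concerns Stein manifolds $(M,\omega,J_0,\psi)$ with an isoperimetric value $m$, a gradient bound with exponent $\delta$, and a bound on either the radial curvature or the Hessian of $\psi$. If $\mu(\{\psi\le a\})$ is $O(a^{(1-\delta)m/2})$ in the first case, or $O(a^{\min(1-\delta,(1+\delta)m/2)})$ in the second, then no uniformly compatible structure is hyperbolic, in the almost-K\"ahler sense recalled in Section~\ref{s:hyp}. She deduced the existence of entire curves in products of tori with ball quotients.

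Later work enlarged the list of examples. Li and Wu \cite{LW} treated asymptotically standard manifolds. Cattalani \cite{Ca} treated $\T^2\times N$ when $N$ is symplectically aspherical, retracts onto a Lagrangian and has at most quadratic homological Dehn function. As reported in \cite{Ng}, Fuchs and Yang observed that a weakly exact Lagrangian in $N$ suffices. Nguyen \cite{Ng} treated surface bundles over $\T^2$ with a compatible symplectic pair, including the Kodaira--Thurston manifold. Liu, Yang and You \cite{LYY} proved a genus zero isoperimetric inequality for compact hyperbolic manifolds. They deduced that an entire curve exists when large regions of the universal cover embed in standard balls of subexponential radius, and in particular on nilmanifolds with invariant forms.

Our first result puts Biolley's theorem in its optimal range. Of her geometric assumptions we keep only the isoperimetric inequality, and only for short loops.

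\begin{intro}[Theorem \ref{t:cap}]
Let $(M,\omega,g)$ be symplectically aspherical and satisfy the isoperimetric condition {\rm(I)} for short loops. If some uniformly tame structure is almost-K\"ahler hyperbolic, then $\mu(W)$ grows at least exponentially with the inradius of $W$.
\end{intro}

Theorem \ref{t:disp} gives the same growth for the displacement energy in coverings of closed manifolds. Our second and main criterion involves no growth at all. The \textbf{flux group} $\Gamma_\omega\subset H^1(M;\R)$ is the set of fluxes of loops of symplectomorphisms.

\begin{intro}[Theorem \ref{t:flux}, Corollary \ref{c:circle}]
Let $(M,\omega)$ be closed and connected. If $\Gamma_\omega\ne0$, or if $M$ has a non-trivial symplectic circle action, then every tame $J$ has an entire curve. If moreover $\omega$ vanishes on $\pi_2(M)$, there is one through every point.
\end{intro}

Thus $\T^2\times N$ is never hyperbolic, with no assumption on the closed symplectic manifold $N$, and nilmanifolds with invariant forms are covered by entire curves. For the torus we prove more.

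\begin{intro}[Theorem \ref{t:torus}]
Let $J$ be tamed by a linear symplectic form on $\T^{2n}$. Any two points are joined by a chain of $2n$ entire curves. In particular, the Kobayashi pseudo-distance vanishes identically.
\end{intro}

Section \ref{s:hyp} fixes the notions of hyperbolicity. Section \ref{s:floer} extracts a Floer cylinder from a bound on $\mu$, and Section \ref{s:tools} bounds the energy of such a cylinder from below. The growth theorems follow in Section \ref{s:links}. Section \ref{s:loops}, which depends only on Section \ref{s:hyp}, treats loops of symplectomorphisms.

\section{Almost complex hyperbolicities}\label{s:hyp}

All manifolds are connected, all structures are smooth, and $S^1=\R/\Z$. A tame $J$ defines a $J$-invariant metric $g_J$ by $|\xi|^2=\omega(\xi,J\xi)$. For this metric a $J$-holomorphic map $u$ is weakly conformal, with area $\int u^*\omega$. Given a metric $g$, we call $J$ \textbf{uniformly tame} if $C^{-1}g\le g_J\le Cg$ for some $C$. The uniformly compatible structures of \cite{Bi} are of this kind.

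As in \cite{Bi}, $(M,\omega,J)$ is \textbf{almost-K\"ahler hyperbolic} if $|df(0)|$ is bounded over all $J$-holomorphic discs $f:\D\to M$. By uniformization, there is then a constant $\rho$ such that
\begin{equation}\label{schwarz}
u^*g_J\le\rho^2h
\end{equation}
for every $J$-holomorphic map $u$ from a Riemann surface with a complete conformal metric $h$ of curvature $-1$. For a closed manifold, or a covering of one with the lifted structures, Brody's lemma says that this is equivalent to the absence of entire curves \cite{KO}.

We write $d_K$ for the \textbf{Kobayashi pseudo-distance}. Pseudo-holomorphic maps do not increase it, so it vanishes along entire curves and rational curves.

We use freely the compactness and removal of singularities theorems of \cite{MS}. We also use the \textbf{monotonicity lemma} \cite{Si}: a non-constant $J$-curve which is properly mapped to a ball of radius $\varepsilon$ and passes through its centre has area at least $a(\varepsilon)>0$, uniformly for centres in a compact set.

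\section{Floer cohomology and Floer cylinders}\label{s:floer}

We define Hamiltonian vector fields by $\omega(\,\cdot\,,X_H)=dH$. A \textbf{Floer cylinder} is a solution on $\R\times S^1$ of
\[
v_s+J(v_t-X_H)=0,
\]
and its \textbf{energy} is $\iint\omega(v_s,Jv_s)\,ds\,dt$. The action of a loop is the area of a spanning disc minus $\int H\,dt$. With these conventions it increases with $s$.

Suppose that $\omega$ vanishes on $\pi_2(M)$. An \textbf{$\omega$-convex domain} is a compact connected domain $W\subset M^{2n}$ with convex contact type boundary. Its Floer cohomology truncated at action $b$ comes with a map $FH^*(W,b)\to H^{*+n}(W,\pp W;\Z_2)$, see \cite{Vi,Bi}. The capacity $\mu(W)$ is the infimum of the $b$ for which the generator of $H^{2n}(W,\pp W;\Z_2)$ is not in the image.

The next statement is a variant of \cite[Theorem 3.1]{Bi}, whose method goes back to Hermann \cite{He}.

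\begin{prop}\label{p:floer}
Let $b>\mu(W)$, let $x$ be an interior point of $W$, and let $\varepsilon>0$. Let $J'$ be a tame structure on the completion $\widehat W$ which is of the standard cylindrical type near $\pp W$ and outside $W$. Then, for some Hamiltonian $H$ vanishing on $W$, there is a non-constant Floer cylinder for $(H,J')$ of energy at most $b$ which passes within $\varepsilon$ of $x$. Its image is relatively compact and its loops are contractible.
\end{prop}

\begin{proof}
Decreasing $b$, we may assume that it is not a Reeb period. We recall what the definition provides. The group $FH^*(W,b)$ is computed by regular pairs $(H_k,J_k)$ converging smoothly to $(H,J')$. Here $H$ vanishes on $W$, and outside $W$ it is a convex function of the collar coordinate, linear at infinity. On $W$ we take $H_k=\delta_kf$, where $\delta_k\downarrow0$ and $f$ is a Morse function whose only local minimum is $x$, with $f(x)=0$.

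The point $x$ represents the generator of $H^{2n}(W,\pp W;\Z_2)$. Since $b>\mu(W)$, it is not closed in the truncated complex. So there is a Floer cylinder $v_k$ for $(H_k,J_k)$, of energy at most $b$, which tends to $x$ at $-\infty$ and to a non-constant orbit outside $W$ at $+\infty$. By the maximum principle, the $v_k$ stay in a fixed compact set.

Shrink $\varepsilon$ so that $\overline B(x,\varepsilon)$ lies in a Darboux chart inside $W$. Translate $v_k$ so that $s=0$ is the first time at which $v_k(s,\cdot)$ meets $\pp B(x,\varepsilon)$. No sphere can bubble off. Hence a subsequence converges in $C^\infty_{\rm loc}$ to a Floer cylinder $v$ for $(H,J')$, of energy at most $b$, such that $v(0,\cdot)$ meets $\pp B(x,\varepsilon)$.

It remains to see that $v$ is not constant. For $s\le0$, let $E_k(s)$ be the energy of $v_k$ on $(-\infty,s]\times S^1$, and let $\|\cdot\|$ be the $L^2(S^1)$ norm in the chart. Stokes' theorem, Wirtinger's inequality and the bound $|X_f|^2\le Cf$ give
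\[
E_k(s)+\delta_k\int_{S^1}f(v_k)\,dt=\int_{(-\infty,s]\times S^1}v_k^*\omega
\le C\|\pp_tv_k\|^2\le C'\Big(\|\pp_sv_k\|^2+\delta_k^2\int_{S^1}f(v_k)\,dt\Big).
\]
For large $k$ it follows that $E_k\le C'\|\pp_sv_k\|^2\le C''E_k'$, so $E_k(s)\le E_k(0)e^{s/C''}$. Therefore, with constants independent of $k$,
\[
\|v_k(0,\cdot)-x\|\le C_1\sum_{j\ge0}E_k(-j)^{1/2}\le C_2\|\pp_sv_k(0,\cdot)\|.
\]
If $v$ were constant, it would thus equal $x$, which does not lie on $\pp B(x,\varepsilon)$.
\end{proof}

\section{Almost complex tools}\label{s:tools}

In \cite{Bi} the curvature bounds serve to cut a disc out of a curve. We avoid them by working with planar pieces, whatever their number of holes.

When $\omega$ vanishes on $\pi_2(M)$, consider the following condition on a metric.
\begin{itemize}
\item[(I)] There are $\ell,\kappa>0$ and $\nu>1$ such that $|\int_D\omega|\le\kappa L^\nu$ for every disc $D$ whose boundary has length $L\le\ell$.
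\end{itemize}
It is unaffected by a bi-Lipschitz change of metric. It holds with $\nu=2$ on coverings of closed symplectically aspherical manifolds. It also holds, with $\nu=m/(m-1)$, on a Stein manifold with an isoperimetric value $m>1$ in the sense of \cite{Bi}, which means that contractible loops bound surfaces with ${\rm area}^{1-1/m}\le C\,{\rm length}$.

Throughout this section $(M,\omega,J)$ is almost-K\"ahler hyperbolic, distances refer to $g_J$, and we are in one of two cases:
\begin{itemize}
\item[(a)] $(M,\omega,J)$ is a covering of a closed manifold, with the lifted structures;
\item[(b)] $\omega$ vanishes on $\pi_2(M)$ and (I) holds. We then consider only curves which send every loop to a contractible loop of $M$.
\end{itemize}

\begin{lemma}\label{l:mono}
There is $a_0>0$ with the following property. If $B(y,1)$ is relatively compact, $\Omega\subset S^2$ is a domain, and $u:\Omega\to B(y,1)$ is a proper non-constant $J$-holomorphic map through $y$, then $u$ has area at least $a_0$.
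\end{lemma}

\begin{proof}
Case (a) is the monotonicity lemma. In case (b), choose a smooth function $\tilde d$ within $1/4$ of $d(y,\cdot)$, with $|\nabla\tilde d|\le2$. For $1/4<t<3/4$, the set $\{\tilde d\circ u\le t\}$ is compact, with area $A(t)>0$. For regular $t$, let $L(t)$ be the total length of its boundary.

Capping the boundary loops by discs produces spheres, on which $\omega$ vanishes. So $A(t)\le\kappa L(t)^\nu$ whenever $L(t)\le\ell$. The coarea formula gives
\[
2A'\ge L\ge\min\big(\ell,(A/\kappa)^{1/\nu}\big)
\]
almost everywhere. Since $1/\nu<1$, integration bounds the area below in terms of $\ell,\kappa,\nu$.
\end{proof}

\begin{lemma}\label{l:poinc}
Let $S$ be a compact connected planar surface with $N\ge1$ boundary circles, and let $h$ be the complete hyperbolic metric on its interior. Every Lipschitz function $0\le\varphi\le1$ with compact support in the interior satisfies
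\[
\int\varphi^2\,dA_h\le4\pi N+4\int|d\varphi|^2_h\,dA_h .
\]
\end{lemma}

\begin{proof}
If $N\ge2$, the interior is the union of a convex core of area $2\pi(N-2)$ and $N$ funnels with metrics $dr^2+\cosh^2r\,d\theta^2$, $r\ge0$. Put $\eta=\sinh r\,d\theta$ on the funnels and $\eta=0$ on the core. If $N=1$, put $\eta=(\cosh r-1)\,d\theta$ in polar coordinates, the core being empty. In both cases $\eta$ is locally Lipschitz, $|\eta|\le1$, and $d\eta=dA_h$ off the core. Hence
\[
\int\varphi^2\,dA_h\le2\pi N-\int2\varphi\,d\varphi\wedge\eta\le2\pi N+\frac12\int\varphi^2\,dA_h+2\int|d\varphi|_h^2\,dA_h.\qedhere
\]
\end{proof}

In case (a), the next proposition also follows from \cite[Corollary 2.8]{LYY}. The argument below is in the spirit of Ahlfors' length--area method. It needs neither compactness nor bounds on the derivatives of $J$.

\begin{prop}\label{p:planar}
There is $c_0>0$ with the following property. If $B=B(y,r)$ is relatively compact, $r>1$, $\Omega\subset S^2$ is a domain, and $u:\Omega\to B$ is a proper non-constant $J$-holomorphic map through $y$, then $u$ has area at least $c_0e^{c_0r}$.
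\end{prop}

\begin{proof}
Hyperbolicity gives $\Omega\ne S^2$. Put $\varrho(z)=d(y,u(z))$ and fix a zero $z_0$ of $\varrho$. For $t<r$, let $\Omega_t$ be the component of $\{\varrho<t\}$ containing $z_0$. It is relatively compact in $\Omega$, and we denote its area by $A(t)$.

Suppose that $t+4<r$. Choose a smooth compact connected surface $G\subset\Omega_{t+2}$ whose interior contains $\overline{\Omega_{t+1}}$. The complement of its interior in $S^2$ is a disjoint union of closed discs. Let $D_1,\dots,D_N$ be those which are not contained in $\Omega$, and let $S\subset\Omega$ be the union of $G$ with the others. Then $S$ has $N\ge1$ boundary circles.

We first bound $N$. Each $\Omega\cap D_i$ is connected, closed in $\Omega$ and non-compact. By properness it contains a path from $\pp D_i$ to a point $z_i$ with $\varrho(z_i)=t+3$, along which $\varrho\le t+3$. On the component of $u^{-1}(B(u(z_i),1))$ containing $z_i$ we have $t+2<\varrho<t+4$. This component therefore misses $G$ and lies in $D_i\cap\Omega_{t+4}$. By Lemma \ref{l:mono},
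\[
a_0N\le A(t+4)-A(t).
\]

Now let $\varphi=\min(1,t+1-\varrho)$ on $\Omega_{t+1}$ and $\varphi=0$ elsewhere. Its Dirichlet integral is conformally invariant, and is at most $A(t+1)-A(t)$. Applying \eqref{schwarz} and Lemma \ref{l:poinc} on $S$, we get
\[
A(t)\le\rho^2\int\varphi^2\,dA_h\le\rho^2\Big(\frac{4\pi}{a_0}+4\Big)\big(A(t+4)-A(t)\big).
\]
So $A(t+4)\ge(1+\theta)A(t)$, where $\theta>0$ depends only on $\rho$ and $a_0$. Since $A(1)\ge a_0$, the proposition follows by iteration.
\end{proof}

\begin{cor}\label{c:cyl}
Let $B=B(y,r)$ be as above. Let $v$ be a non-constant Floer cylinder through $y$ in a symplectic manifold containing a neighbourhood $U$ of $\overline B$. Suppose that on $U$ the almost complex structure is $J$ and $X_H=0$, and that $v_s\to0$ uniformly as $s\to\pm\infty$. Then $v$ has energy at least $c_0e^{c_0r}$.
\end{cor}

\begin{proof}
We may assume that the energy is finite. Suppose that $v(s_k,\cdot)$ meets $\overline B$ for a sequence $s_k\to+\infty$. Since $|v_t|=|v_s|$ over $U$, a subsequence of these loops converges to a point $q\in\overline B$.

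Fix a small $\varepsilon>0$. For large $k<l$, the set $v([s_k,s_l]\times S^1)$ cannot reach $\pp B(q,2\varepsilon)$: monotonicity would give it energy at least $a(\varepsilon)$, whereas this energy tends to $0$. So $v\to q$ at $+\infty$, and $v$ extends $J$-holomorphically over that end. The same reasoning applies at $-\infty$.

After these extensions, $v$ is defined on a domain of $S^2$ and $v^{-1}(\overline B)$ is compact. Let $\Omega$ be a component of $v^{-1}(B)$ containing a preimage of $y$. Then $v:\Omega\to B$ is proper. It is not constant, for otherwise $\Omega$ would be open and closed, and $v$ would be constant. Its area is at most the energy of $v$, and Proposition~\ref{p:planar} applies.
\end{proof}

The cylinders used below have finite energy. They also have bounded derivatives of all orders, because no sphere can bubble off. The condition $v_s\to0$ is therefore automatic.

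\section{Links between symplectic and complex hyperbolicities}\label{s:links}

\subsection{Main theorems}

Write $r(W)=\max_{x\in W}d_g(x,\pp W)$ for the inradius of $W$.

\begin{thm}\label{t:cap}
Let $\omega$ vanish on $\pi_2(M)$, and let $g$ be a metric satisfying {\rm(I)}. If some uniformly tame $J$ is almost-K\"ahler hyperbolic, then there is $c>0$ such that
\[
\mu(W)\ge c\,e^{c\,r(W)}
\]
for every $\omega$-convex domain with $r(W)\ge1/c$. Consequently, if there are $\omega$-convex domains $W_j$ with $r(W_j)\to\infty$ and $\mu(W_j)\le e^{o(r(W_j))}$, then no uniformly tame $J$ is almost-K\"ahler hyperbolic.
\end{thm}

\begin{proof}
We may take $g=g_J$. Let $d(x,\pp W)=r>3$ and $b>\mu(W)$. The space of tame structures on a vector space is contractible, so there is a $J'$ as in Proposition \ref{p:floer} which equals $J$ on $B(x,r-1)$. We obtain a non-constant cylinder of energy at most $b$ through a point $y$ with $d(x,y)<1$. Its loops lying in $W$ are contractible in $\widehat W$, hence in $W$. Corollary \ref{c:cyl}, applied to $B(y,r-2)$, gives $b\ge c_0e^{c_0(r-2)}$.
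\end{proof}

The subexponential range is optimal. In complex hyperbolic space, a metric ball of radius $r$ has capacity $\pi\sinh^2r$ \cite[\S2.2]{Bi}. Multiplying the form and the metric by $\lambda^2$ changes this to $\pi\lambda^2\sinh^2(r/\lambda)$. So, for every $\varepsilon>0$, growth $O(e^{\varepsilon r})$ occurs on a hyperbolic manifold. We do not know whether (I) can be dropped.

The \textbf{displacement energy} $e(U)$ is the infimum of $\int_0^1\osc P_\sigma\,d\sigma$ over compactly supported Hamiltonians $P_\sigma$ whose time one map sends $U$ off itself. The next theorem needs neither convexity nor asphericity.

\begin{thm}\label{t:disp}
Let $(M,\omega)$ be a non-compact covering of a closed symplectic manifold which has a hyperbolic tame structure $J$. Then, for the lifted metric $g_J$, every $x\in M$ and every $r>2$,
\[
e(B(x,r))\ge\tfrac12c_0e^{c_0(r-1)}.
\]
\end{thm}

\subsection{Applications}

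The first corollary is to be compared with the polynomial conditions of \cite{Bi} quoted in the introduction. As there, a Stein manifold need not be integrable or complete.

\begin{cor}
Let $(M,\omega,J_0,\psi)$ be a Stein manifold satisfying {\rm(I)}, with $|\nabla\psi|^2/\psi=O(\psi^\delta)$ at infinity for some $\delta<1$. If
\[
\liminf_{a\to\infty}\ a^{-(1-\delta)/2}\log\mu(\{\psi\le a\})\le0,
\]
where $a$ runs through regular values, then no uniformly tame $J$ is almost-K\"ahler hyperbolic.
\end{cor}

\begin{proof}
The function $\psi^{(1-\delta)/2}$ has bounded gradient at infinity. So $\{\psi\le a\}$ has inradius at least $c\,a^{(1-\delta)/2}$ for large $a$, and Theorem \ref{t:cap} applies.
\end{proof}

The second corollary extends the main theorem of \cite{Ng} to all dimensions, and requires no symplectic pair.

\begin{cor}
Let $(M^{2n},\omega)$ be closed, with closed $1$-forms $\alpha_1,\alpha_2$ such that $\alpha_1\wedge\alpha_2\wedge\omega^{n-1}$ vanishes nowhere. This holds if $M$ fibres over $\T^2$ with symplectic fibres. Then every tame $J$ has an entire curve.
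\end{cor}

\begin{proof}
On the universal cover, $\alpha_i=df_i$ with $f_i$ Lipschitz and $f_i(x)=0$, and $df_2(X_{f_1})$ is bounded away from $0$. So the flow of $f_1$ displaces $B(x,r)$ in time $O(r)$, and it does so within a ball of radius $O(r)$. Cutting $f_1$ off outside that ball gives $e(B(x,r))=O(r^2)$. Now apply Theorem \ref{t:disp}.
\end{proof}

\subsection{Proof of Theorem \ref{t:disp}}

We combine the commutator trick of Eliashberg and Polterovich \cite{EP} with Gromov's continuation method \cite{Gr}. Let $P_\sigma$ generate an isotopy $\psi_\sigma$ such that $\psi_1$ displaces $B(x,r)$, and put $b=\int_0^1\osc P_\sigma\,d\sigma$. Assume for a contradiction that
\begin{equation}\label{small}
2b<c_0e^{c_0(r-1)}.
\end{equation}
Let $K$ be a function supported in $B(x,r)$ and equal to $T=2b+3$ near $\overline B(x,r-1)$, and let $k_t$ be its flow.

\paragraph{The equation.}
For $L>0$, choose smooth functions with values in $[0,1]$ as follows:
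\begin{itemize}
\item $\sigma(s)$ is $1$ for $|s|\le L$, is $0$ for $|s|\ge L+1$, and is monotone on each side;
\item $\lambda(t)$ is $0$ near $t=0$ and $1$ for $t\ge1/3$;
\item $\chi(t)$ is monotone, is $1$ for $t\le2/3$, and is $0$ near $t=1$.
\end{itemize}
For $\tau\in[0,1]$ set
\[
\Phi_{s,t}=k_{\tau\lambda(t)}\circ\psi_{\sigma(s)}\circ k_{\tau\lambda(t)}^{-1}\circ\psi_{\sigma(s)}^{-1}.
\]
Let $F^0$ and $H$ be the compactly supported Hamiltonians generating this family in the directions $s$ and $t$, and put $F=\chi(t)F^0$. Both $F$ and $H$ vanish near $t=0$, near $t=1$, and for $|s|\ge L+1$. So the equation
\begin{equation}\label{conn}
(v_s-X_F)+J(v_t-X_H)=0
\end{equation}
makes sense on $S^2=(\R\times S^1)\cup\{\pm\infty\}$. Let $\mathcal S_L$ be the set of pairs $(\tau,v)$, where $v:S^2\to M$ is a null-homotopic solution with $v(0,0)=x$.

For $|s|\le L$ we have $F=0$ and
\[
H=\tau\lambda'(t)\big(K-K\circ\psi_1^{-1}\circ k_{\tau\lambda(t)}^{-1}\big).
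\]
Since $\psi_1$ displaces $B(x,r)$, this Hamiltonian equals $\tau\lambda'(t)T$ near $\overline B(x,r-1)$.

\paragraph{Energy.}
Put $\mathcal R=\pp_sH-\pp_tF+\omega(X_F,X_H)$. A solution of \eqref{conn} satisfies
\begin{equation}\label{energy}
|v_s-X_F|^2=\omega(v_s,v_t)-\pp_s(H\circ v)+\pp_t(F\circ v)+\mathcal R\circ v.
\end{equation}
For $t\le2/3$, the equality of the mixed derivatives of $\Phi$ gives $X_{\mathcal R}=0$. Hence $\mathcal R=0$ there, as it has compact support. For $t\ge2/3$ we have $\mathcal R=-\chi'F^0$. By the composition formula for Hamiltonians, each value of $F^0$ is $\sigma'(s)$ times a difference of two values of $P_{\sigma(s)}$. So the integral of $\sup_M|\mathcal R|$ over each of the half-cylinders $s\le0$ and $s\ge0$ is at most $b$.

Define
\[
\mathcal A(\tau,v)=\int_{s\le0}v^*\omega-\int_{S^1}H(0,t,v(0,t))\,dt.
\]
Integrate \eqref{energy} over the two halves and use $\int v^*\omega=0$. The two energies are at most $\mathcal A+b$ and $-\mathcal A+b$. Thus
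\begin{equation}\label{bounds}
|\mathcal A|\le b,\qquad\iint|v_s-X_F|^2\le2b .
\end{equation}

\paragraph{The middle loop is short.}
The solutions have uniformly bounded gradient, since rescaling would otherwise produce an entire curve in the closed quotient. In particular $\mathcal S_L$ is compact.

As $L\to\infty$, the length of $v(0,\cdot)$ tends to $0$ uniformly on $\mathcal S_L$. Otherwise a subsequence would converge to a non-constant Floer cylinder through $x$, of energy at most $2b$, for a Hamiltonian with $X_H=0$ near $\overline B(x,r-1)$. This contradicts Corollary \ref{c:cyl} and \eqref{small}.

Fix a large $L$. Cap $v|_{s\le0}$ by a small disc near $x$, of area at most $1$ in absolute value, and let $\mathfrak n(\tau,v)$ be the $\omega$-area of the resulting sphere. The function $\mathfrak n$ is locally constant on $\mathcal S_L$, and \eqref{bounds} gives $|\mathfrak n-\tau T|\le b+1$. So the set $\mathcal S'=\{\mathfrak n\le b+1\}$ is open and closed in $\mathcal S_L$. It contains all solutions with $\tau=0$ and none with $\tau=1$.

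\paragraph{Degree.}
For each $\tau$, equation \eqref{conn} with the point constraint is a Fredholm problem of index $0$. Its solution set remains compact when $(F,H)$ is scaled down to $0$, again by rescaling. At the end of this deformation the only solution is the constant $x$, which is regular. So the degree modulo $2$ is $1$.

Since $\mathcal S'$ is compact and open in $\mathcal S_L$, its contribution to the degree is independent of $\tau$. But this contribution is $1$ at $\tau=0$ and $0$ at $\tau=1$. This contradiction proves the theorem.\qed

\section{Going further: loops of symplectomorphisms}\label{s:loops}

\subsection{Main results}

Let $(M,\omega)$ be closed. Let $(\phi_t)_{t\in S^1}$ be a smooth loop of symplectomorphisms with $\phi_0={\rm id}$, generated by vector fields $X_t$. Its \textbf{flux} is
\[
\Flux(\phi)=\int_0^1[\iota_{X_t}\omega]\,dt\in H^1(M;\R).
\]
Up to sign, its value on a loop of $M$ is the area of the torus which that loop sweeps out. Lifting the isotopy to the universal cover $\widetilde M$, we obtain at time $1$ a deck transformation $\gamma$. It is trivial exactly when the orbits $t\mapsto\phi_t(x)$ are contractible.

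\begin{thm}\label{t:flux}
Let $J$ be any tame structure on $M$.
\begin{enumerate}
\item If $\Flux(\phi)\ne0$, then $J$ has an entire curve.
\item On $\widetilde M$, we have $d_K(\tilde x,\gamma\tilde x)=0$ for every $\tilde x$.
\item Suppose that $\omega$ vanishes on $\pi_2(M)$. Then for every $x\in M$ there is a $J$-holomorphic map $u:\R\times S^1\to M$ with bounded derivative, such that $u(0,0)=x$ and $u(0,\cdot)$ is homotopic to the orbit of $x$. It is non-constant if $\gamma\ne1$, and in particular if $\Flux(\phi)\ne0$.
\end{enumerate}
\end{thm}

Part 1 says that the existence of one hyperbolic tame structure forces $\Gamma_\omega=0$. This was known under the stronger assumption that $\omega$ has a bounded primitive on $\widetilde M$ \cite[Proposition 7.1]{Ke}. Without asphericity, we do not know whether non-zero flux gives an entire curve through every point.

\begin{thm}\label{t:torus}
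Let $J$ be tamed by a linear symplectic form on $\T^{2n}=\R^{2n}/\Z^{2n}$. Any two points are joined by a chain of $2n$ non-constant $J$-holomorphic cylinders $\R\times S^1\to\T^{2n}$ with bounded derivative. The pseudo-distance $d_K$ vanishes identically, both on $\T^{2n}$ and on its universal cover.
\end{thm}

\subsection{Applications and examples}

A compact hyperbolic complex manifold has a finite automorphism group. Here is a symplectic counterpart, in which the action is not required to preserve $J$.

\begin{cor}\label{c:circle}
If a closed symplectic manifold has a non-trivial symplectic circle action, then every tame $J$ has an entire curve. If $\omega$ vanishes on $\pi_2$, there is one through every point.
\end{cor}

\begin{proof}
A non-Hamiltonian action is a loop with non-zero flux, so Theorem \ref{t:flux} applies. For a Hamiltonian action, McDuff \cite{Mc} proved that some genus zero Gromov--Witten invariant with a point constraint, in a non-zero class, does not vanish. Every tame $J$ then has a rational curve through every point.
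\end{proof}

\begin{cor}
For every closed symplectic manifold $N$, every $J$ tamed by a product form on $\T^2\times N$ has an entire curve.
\end{cor}

\begin{proof}
By Moser's theorem we may take the form on $\T^2$ to be linear. Then rotate that factor.
\end{proof}

\begin{cor}
Let $\Lambda\backslash G$ be a compact nilmanifold with a symplectic form whose lift to $G$ is left-invariant. For every tame $J$, every point lies on an entire curve with bounded derivative.
\end{cor}

\begin{proof}
The lattice $\Lambda$ contains a non-trivial element $\exp\xi$ of the centre of $G$. The translations by $\exp(t\xi)$ form a loop of symplectomorphisms with non-contractible orbits. Since $\pi_2=0$, part 3 of Theorem \ref{t:flux} applies.
\end{proof}

\subsection{Spheres containing a long holomorphic annulus}

The idea is to perturb the Cauchy--Riemann equation on $S^2$ along a long neck, in such a way that composing with $\phi_t$ removes the perturbation there. Long necks with a cohomologically injective evaluation map were used by Hofer \cite{Ho}. The action of loops on Floer's equation was used by Seidel \cite{Se}, and applied to the flux by Lalonde, McDuff and Polterovich \cite{LMP}.

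Put $J_t=\phi_t^*J$ and $Y_t=\phi_t^*X_t$. Each $J_t$ is tame, so we may fix a contraction of the loop $(J_t)$ to $J$ through tame structures. For $L>1$ it provides a smooth family $J_{s,t}$ on $S^2=(\R\times S^1)\cup\{\pm\infty\}$, equal to $J_t$ for $|s|\le L+1$ and to $J$ for $|s|\ge L+2$. These structures range in a compact set which does not depend on $L$.

Let $\beta(s)\in[0,1]$ be smooth, equal to $1$ for $|s|\le L$ and to $0$ for $|s|\ge L+1$. Consider the maps $v:S^2\to M$ satisfying
\begin{equation}\label{neck}
v_t+\beta(s)Y_t(v)=J_{s,t}(v)\,v_s .
\end{equation}
The map
\begin{equation}\label{gauge}
u(s,t)=\phi_t(v(s,t))
\end{equation}
has $u_s=d\phi_t(v_s)$ and $u_t=d\phi_t(v_t+Y_t)$. It is therefore \emph{$J$-holomorphic on $[-L,L]\times S^1$}.

Following Gromov \cite{Gr}, define $\hat J$ on $S^2\times M$ by requiring that it be $J_{s,t}$ on the fibres and that $\hat J\pp_s=\pp_t-\beta Y_t$. Near the poles it is the product structure. The projection to $S^2$ is holomorphic, and the $\hat J$-holomorphic sections are the graphs of the solutions of \eqref{neck}. For large $N$, the form $N\omega_{S^2}\oplus\omega$ tames both $\hat J$ and the product structure.

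Let $\overline{\mathcal M}$ be the compact space of genus zero stable $\hat J$-holomorphic maps in the class $[S^2\times{\rm pt}]$ with one marked point. Let ${\rm ev}:\overline{\mathcal M}\to S^2\times M$ be the evaluation map. An element $w$ consists of the graph of a solution $v$ together with trees of spheres in the fibres, and its total $\omega$-area is $0$. Set
\[
Z={\rm ev}^{-1}\big(\{(0,0)\}\times M\big),
\]
and let $p:Z\to M$ be the second component of ${\rm ev}$.

We use the existence of Gromov--Witten invariants in the following form \cite[\S9]{Pa}. For a tame structure on a closed symplectic manifold, the space of stable maps carries a virtual fundamental class, which is a linear form on its rational \v Cech cohomology. Its push-forward by the evaluation map does not depend on the tame structure. It is the usual fundamental class when all the maps are regular and have no automorphisms. From now on, cohomology means \v Cech cohomology with real coefficients.

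\begin{lemma}\label{l:inj}
The map $p^*:H^*(M)\to H^*(Z)$ is injective. In particular, $p$ is onto.
\end{lemma}

\begin{proof}
For the product structure, the stable maps in our class are the graphs of constants, and they are regular. The evaluation map is then a diffeomorphism. So, for $\hat J$ as well, ${\rm ev}^*$ is non-zero on the top cohomology of $S^2\times M$.

Suppose that $\xi\neq0$ and $p^*\xi=0$. By Poincar\'e duality we may assume that $\xi$ has top degree. By continuity of \v Cech cohomology, the pull-back of $\xi$ vanishes on an open neighbourhood of $Z$ in $\overline{\mathcal M}$. The pull-back of $[\omega_{S^2}]$ vanishes on $\overline{\mathcal M}\setminus Z$. These two open sets cover $\overline{\mathcal M}$, so ${\rm ev}^*([\omega_{S^2}]\times\xi)=0$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{t:flux} and \ref{t:torus}}

\paragraph{Part 1 of Theorem \ref{t:flux}.}
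Let $\mathcal L$ be the space of smooth loops in $M$. Let $\mathfrak a\in H^1(\mathcal L)$ be the class which assigns to a loop of loops the $\omega$-area of the corresponding torus. Near each $\gamma_0\in\mathcal L$ it has a local primitive, namely the area of the thin geodesic cylinder from $\gamma_0$ to a nearby loop. The map $o:M\to\mathcal L$ given by $o(x)(t)=\phi_t^{-1}(x)$ satisfies
\begin{equation}\label{orbit}
o^*\mathfrak a=\pm\Flux(\phi).
\end{equation}

Assume that $J$ has no entire curve. Each $J_t$ is isomorphic to $J$ and hence has no spheres. So no element of $Z$ has a bubble over $|s|\le L+1$. It follows that $p(w)=v(0,0)=u(0,0)$, and that the middle loop defines a continuous map
\[
m:Z\to\mathcal L,\qquad m(w)=v(0,\cdot).
\]
We compute $m^*\mathfrak a$ in two ways.

First, let $a(w)$ be the $\omega$-area of the part of $w$ lying over $s\le0$, bubbles included. Let $w_k\to w$ in $Z$. The convergence is smooth near $s=0$, and Gromov convergence preserves homology classes. So, for large $k$, the parts of $w_k$ and $w$ over $s\le0$ are homologous up to the thin cylinder from $m(w)$ to $m(w_k)$. Hence $a(w_k)-a(w)$ is the area of that cylinder. In other words, the function $a$, which is defined on all of $Z$, differs by locally constant functions from the pull-backs of the local primitives of $\mathfrak a$. Therefore
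\[
m^*\mathfrak a=0.
\]

Second, lift $u$ to the strip $[-L,L]\times\R$. This strip contains the disc of radius $L$ about each point $(0,t)$, so \eqref{schwarz} gives $|u_t(0,t)|\le2\rho/L$. Choose $L$ so that $2\rho/L$ is less than the injectivity radius of $M$. The loop $u(0,\cdot)$ then contracts to $p(w)$ along geodesics, continuously in $w$. Applying $\phi_t^{-1}$ to this contraction gives a homotopy from $m$ to $o\circ p$. By \eqref{orbit},
\[
m^*\mathfrak a=\pm\,p^*\Flux(\phi).
\]
Lemma \ref{l:inj} now gives $\Flux(\phi)=0$, which proves part 1.

\paragraph{Part 2.}
Let $\tilde x$ lie over $x\in M$. For each $L$, Lemma \ref{l:inj} gives $w\in Z$ with $p(w)=x$. Since $J_{0,0}=J$, the point $x$ is joined to $y=v(0,0)$ by a chain of $J$-spheres, possibly empty. Lifting this chain, we get a point $\tilde y$ with $d_K(\tilde x,\tilde y)=0$.

The sphere $v$ lifts to $\widetilde M$. So the lift of $u$ to the strip with $\tilde u(0,0)=\tilde y$ satisfies $\tilde u(0,1)=\gamma\tilde y$. Restricting it to the disc of radius $L$ gives $d_K(\tilde y,\gamma\tilde y)=O(1/L)$. As $\gamma$ preserves $d_K$, we have $d_K(\tilde x,\gamma\tilde x)=O(1/L)$ for all large $L$. This proves part 2.

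\paragraph{Part 3.}
Now there are no bubbles, and $Z$ consists of the solutions of \eqref{neck}. We claim that their derivatives, measured on the flat cylinder, are bounded independently of $L$.

By \eqref{neck} and tameness, there are constants $c,C>0$ independent of $L$ such that
\[
\omega(v_s,v_t)=\omega(v_s,J_{s,t}v_s)-\beta\,\omega(v_s,Y_t)\ge c\,|dv|^2-C.
\]
So the function $\alpha(s)=\int_{(-\infty,s]\times S^1}v^*\omega$ satisfies
\begin{equation}\label{ode}
\alpha'(s)\ge c\int_{S^1}|dv(s,t)|^2\,dt-C .
\end{equation}
It tends to $0$ at both ends. Hence $|\alpha|$ attains its maximum at a point $s_*$ where $\alpha'(s_*)=0$. By \eqref{ode}, the loop $v(s_*,\cdot)$ has length at most $\sqrt{C/c}$, and $\alpha(s_*)$ is the area of a disc spanning it.

Since $\omega$ vanishes on $\pi_2(M)$, this area depends only on the loop. It is bounded on contractible loops of bounded length. Indeed, after reparametrization, Ascoli's theorem places each such loop uniformly close to one of finitely many, and the thin cylinder between the two has bounded area. Thus $|\alpha|\le A_0$, with $A_0$ independent of $L$ and $v$. Integrating \eqref{ode} gives
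\[
c\int_{[s,s+1]\times S^1}|dv|^2\le2A_0+C\qquad\text{for every }s .
\]
If the gradients were unbounded, rescaling would therefore give a non-constant plane of finite energy for some tame structure. It would extend to a sphere, which is impossible. This proves the claim, and elliptic regularity bounds the higher derivatives.

By Lemma \ref{l:inj}, for each $L$ there is a solution with $v(0,0)=x$. As $L\to\infty$, a subsequence of the maps \eqref{gauge} converges in $C^\infty_{\rm loc}$ to a $J$-holomorphic cylinder through $x$ with bounded derivative. The loops $v(0,\cdot)$ are contractible, so the middle loop of the limit is homotopic to the orbit of $x$.

Finally, the area of a spanning disc is a global primitive of $\mathfrak a$ on the space of contractible loops. By \eqref{orbit}, contractible orbits therefore force $\Flux(\phi)=0$. This completes the proof of Theorem \ref{t:flux}.\qed

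\paragraph{Theorem \ref{t:torus}.}
Write $\T=\T^{2n}$ and $k=2n$, and let $e_1,\dots,e_k$ be the standard basis of $\Z^k$. Fix $L$. For the loop of translations by $te_i$, let $p_i:Z_i\to\T$ be as above, and define
\[
q_i:Z_i\times S^1\to\T,\qquad q_i(v,t)=u(0,t)=v(0,t)+te_i .
\]
Since $v$ lifts to $\R^k$, a linear homotopy joins $q_i$ to the map $(v,t)\mapsto p_i(v)+te_i$. Consider
\[
\Psi=(p_1,\ p_2-q_1,\ \dots,\ p_k-q_{k-1},\ q_k):\ \prod_{i=1}^k(Z_i\times S^1)\longrightarrow\T^{\,k+1},
\]
where $\T^{\,k+1}$ denotes the product of $k+1$ copies of $\T$. This map is homotopic to $\Theta\circ\prod_i(p_i\times{\rm id})$, where
\[
\Theta\big((x_i,t_i)_i\big)=\big(x_1,\ x_2-x_1-t_1e_1,\ \dots,\ x_k-x_{k-1}-t_{k-1}e_{k-1},\ x_k+t_ke_k\big).
\]
The map $\Theta$ is an injective homomorphism between tori of dimension $k(k+1)$, so it is an isomorphism. By Lemma \ref{l:inj} and the K\"unneth formula, $\Psi^*$ is injective. Hence $\Psi$ is onto.

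Given $x,y\in\T$, take a preimage of $(x,0,\dots,0,y)$. It provides $J$-holomorphic maps $u_i:[-L,L]\times S^1\to\T$ and times $t_i\in S^1$ with
\[
u_1(0,0)=x,\qquad u_{i+1}(0,0)=u_i(0,t_i),\qquad u_k(0,t_k)=y .
\]
By the bounds in the proof of part 3, a subsequence converges as $L\to\infty$. The limits are cylinders with bounded derivative which satisfy the same relations. They are non-constant, since $u_i(0,\cdot)$ represents $e_i$. In particular $d_K(x,y)=0$.

Lifting the chain shows that each lift of $x$ is at pseudo-distance $0$ from some lift of $y$. By part 2 of Theorem \ref{t:flux}, any two lifts of $y$ are at pseudo-distance $0$. So $d_K$ also vanishes on $\R^{2n}$.\qed

\end{document}
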